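\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\dist}{dist}

\title{Generic Realizability of the Poisson Boundary}
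\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every countable group, and more generally every second countable locally compact group, acts on a compact metrizable space which is the Poisson boundary of a Baire generic random walk. The space is a quotient of the Furstenberg boundary, and the generic walk has exactly one stationary measure on it. The quotients with this property are precisely those containing a point with amenable stabilizer. For amenable groups this is the theorem of Kaimanovich--Vershik and Rosenblatt. In the opposite direction, an ICC group which is not $C^*$-simple has no separable metrizable bordification realizing the Poisson boundary of all measures of finite entropy. The same holds for every finitely generated amenable group which is not virtually nilpotent.
\end{abstract}

\maketitle

\section{Introduction}

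Let $\mu$ be a probability measure on a countable group $G$, and let $w_n=g_1\cdots g_n$ be the random walk with independent increments of law $\mu$. A bounded function $h$ on $G$ is \emph{harmonic} if $h(g)=\int h(gs)\,d\mu(s)$ for all $g$. A probability measure $\nu$ on a compact metrizable $G$-space $X$ is \emph{stationary} if $\mu*\nu=\nu$. In that case each bounded Borel function $F$ on $X$ gives a harmonic function
\[
P_\nu F(g)=\int_X F(gx)\,d\nu(x).
\]
Following Furstenberg \cite{Fur73}, we say that $(X,\nu)$ \emph{is the Poisson boundary} of $(G,\mu)$ if $w_n\nu$ converges almost surely to a point mass $\delta_\xi$, and every bounded harmonic function has the form $P_\nu F$. Every shift-invariant measurable function of the sample path is then a function of $\xi$.

Furstenberg attached a second boundary to $G$, which involves no measure. A compact $G$-space is \emph{strongly proximal} if the orbit closure of every probability measure on it contains a point mass. It is a \emph{topological boundary} if it is also minimal. All topological boundaries are quotients of a universal one, the \emph{Furstenberg boundary} $\partial_FG$. We refer to \cite{Fur73,Gla76} for background.

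The subject began with the discovery that the two constructions agree for semisimple Lie groups \cite{Fur63}. A group is amenable exactly when $\partial_FG$ is a point, and Furstenberg conjectured that such a group carries a generating measure whose Poisson boundary is a point as well. This was proved by Kaimanovich and Vershik \cite{KV83} and by Rosenblatt \cite{Ros81}. For non-amenable groups, Poisson boundaries have been identified with topological boundaries in many cases, such as lattices \cite{Fur71} and hyperbolic groups \cite{Kai00,CFFT}. Each of these identifications uses the geometry of the group in question.

Chawla and Frisch \cite{CF25} recently showed that no identification can cover all measures. Call a non-trivial group \emph{ICC} if all its non-trivial conjugacy classes are infinite. They proved that if $G$ has an ICC quotient, then the Poisson boundary of any generating measure can be strictly enlarged by a randomized stopping time. Stationary measures remain stationary under this operation, so no space serves for every $\mu$, not even the Gromov boundary of a free group.

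Their theorem leaves two questions. Can a single space serve for \emph{most} measures? And can a single space serve for all measures of finite entropy, as it does for hyperbolic groups \cite{CFFT}? Our main result answers the first question positively for every group. We say that a property holds for \emph{generic} $\mu$ if it holds on a dense $G_\delta$ set of probability measures for the total variation norm. The same convention applies within the space of symmetric measures.

\begin{theorem}\label{thm:countable}
Every infinite countable group $G$ has a metrizable compactification $G\sqcup X$, with $X$ a topological boundary, such that the following holds for generic $\mu$ and for generic symmetric $\mu$. The random walk converges in probability to a random point of $X$, the law $\nu$ of this point is the only stationary measure on $X$, and $(X,\nu)$ is the Poisson boundary of $(G,\mu)$.
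\end{theorem}

To our knowledge, it was not known that an arbitrary group carries even one measure whose Poisson boundary has a uniquely stationary compact model. Such models are the starting point of the rigidity results of Hartman and Kalantar \cite{HK23,HK24}.

Theorem \ref{thm:countable} comes from a more precise statement, which does not need discreteness. For a second countable locally compact group $G$, let $\cP(G)$ be the space of probability measures which are absolutely continuous with respect to Haar measure, and let $\cP_s(G)$ be the subspace of symmetric ones. Both are complete for the total variation norm. The definitions above apply without change. A measure in $\cP(G)$ is \emph{admissible} if its support generates $G$ as a closed semigroup.

\begin{theorem}\label{thm:main}
Let $G$ be a second countable locally compact group. For a metrizable topological boundary $X$ of $G$, the following are equivalent.
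\begin{enumerate}
\item[(i)] Some point of $X$ has amenable stabilizer.
\item[(ii)] For some admissible $\mu$ and some stationary $\nu$, the space $(X,\nu)$ is the Poisson boundary of $(G,\mu)$.
\item[(iii)] For generic $\mu\in\cP(G)$ and for generic $\mu\in\cP_s(G)$, there is a unique stationary measure $\nu$ on $X$, and $(X,\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{enumerate}
Moreover, $G$ always has a metrizable topological boundary with these properties.
\end{theorem}

Condition (i) passes from $X$ to any boundary which maps onto it. Thus Furstenberg's two boundaries agree for all groups, in the sense that every sufficiently large metrizable quotient of $\partial_FG$ is the Poisson boundary of a generic walk.

When $X$ is a point, Theorem \ref{thm:main} is the theorem of Kaimanovich--Vershik and Rosenblatt. It also gives identifications with no discrete geometry behind them. For instance, $\mathrm{SL}_d(\mathbb{Q})$ acts on the variety of complete real flags with solvable stabilizers. So this variety alone, without any $p$-adic factor, is the Poisson boundary of a generic measure on $\mathrm{SL}_d(\mathbb{Q})$.

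One consequence does not mention random walks.

\begin{corollary}\label{cor:stabilizer}
The Furstenberg boundary of a second countable locally compact group contains a point with amenable stabilizer.
\end{corollary}

\begin{proof}
Take a preimage in $\partial_FG$ of a point as in Theorem \ref{thm:main}(i).
\end{proof}

For discrete groups all these stabilizers are amenable \cite{BKKO}. For locally compact groups the usual argument gives only relative amenability in the sense of Caprace and Monod \cite{CM14}.

For the remaining results $G$ is countable, and we use the notion of realization from \cite{CF25}, restricted to separable metrizable spaces.

\begin{definition}
A \emph{bordification} of $G$ is a separable metrizable space $\widehat G\supset G$ to which left translations extend as an action by homeomorphisms. It is a \emph{compactification} if it is compact and $G$ is dense in it. It \emph{realizes the Poisson boundary} of $\mu$ if $w_n$ converges almost surely in $\widehat G$, and every shift-invariant measurable function of the sample path is almost surely a Borel function of the limit.
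\end{definition}

The next theorem shows that restricting to topological boundaries loses nothing.

\begin{theorem}\label{thm:converse}
Suppose that a compactification of $G$ realizes the Poisson boundary for a non-meagre set of measures. Then it is strongly proximal, and its unique minimal closed invariant subset satisfies the conditions of Theorem \ref{thm:main}.
\end{theorem}

We turn to the second question. Here the obstruction comes from operator algebras. A group is \emph{$C^*$-simple} if its reduced $C^*$-algebra is simple, or equivalently if it acts freely on its Furstenberg boundary \cite{KK17,BKKO}.

\begin{theorem}\label{thm:entropy}
Suppose that $G$ has an amenable normal subgroup, possibly trivial, such that the quotient is ICC and not $C^*$-simple. Then for every bordification of $G$ there is a symmetric, fully supported measure of finite entropy whose Poisson boundary it does not realize.
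\end{theorem}

A $C^*$-simple group has no non-trivial amenable normal subgroup. So Theorem \ref{thm:entropy} applies to $\mathrm{SL}_2(\ZZ)\ltimes\ZZ^2$ and to every amenable group with an ICC quotient. The latter include all finitely generated amenable groups which are not virtually nilpotent (see \cite{FHTV}). The hypothesis on $C^*$-simplicity cannot be dropped, since the conclusion fails for free groups \cite{CFFT}. The failure in Theorem \ref{thm:entropy} may be a failure of convergence. This is unavoidable: on $(\ZZ/2\ZZ)\wr\ZZ^3$, the lamp configurations give the Poisson boundary of a finite entropy walk whenever they stabilize \cite{FS}.

On the lamplighter group over $\ZZ$ we can locate the threshold. The space of limit configurations realizes the Poisson boundary of the walks with finite first moment and positive drift on $\ZZ$ (see \cite{Kai91,Kai00}). No choice of boundary allows a weaker moment condition.

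\begin{theorem}\label{thm:lamplighter}
Let $G=(\ZZ/2\ZZ)\wr\ZZ$ with its standard word length, and let $\varphi\geq0$ be non-decreasing with $\varphi(r)/r\to0$. For every bordification of $G$ there is a measure $\mu$ whose Poisson boundary it does not realize, such that $\supp\mu$ generates $G$ as a group, $\mu$ has finite entropy and finite positive drift on $\ZZ$, and $\sum_g\mu(g)\varphi(|g|)<\infty$.
\end{theorem}

\begin{remark}
In Theorem \ref{thm:countable} the measures $w_n\nu$ converge almost surely, but the points $w_n$ are only shown to converge in probability. This cannot be improved for all groups. A generic walk on $\ZZ$ is recurrent, because recurrence is a $G_\delta$ condition and centered finitely supported measures are dense. We do not know whether it can be improved for all non-amenable groups. We also do not determine which $C^*$-simple groups have a universal bordification for finite entropy, or whether every group has one for finitely supported measures.
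\end{remark}

Our arguments build on several earlier ones. Adding a rare jump adapted to the steps before it is the method of \cite{KV83,Ros81}. Kaimanovich \cite{Kai02} applied it to amenable normal subgroups, and Willis \cite{Wil90} studied Poisson boundaries through quotients of $L^1(G)$, as we do in Lemma \ref{lem:maximal}. Hartman and Kalantar \cite{HK23} used rare jumps to obtain unique stationarity on reduced $C^*$-algebras, and Proposition \ref{prop:unique} is a version of their argument. Alpeev \cite{Alp24,Alp25} related stabilizers in the Poisson boundary, in particular that of a generic measure, to $C^*$-simplicity. The new part of Theorem \ref{thm:main} is that $X$ accounts for all bounded harmonic functions.

The measures in Theorem \ref{thm:entropy} are of the kind introduced by Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV} and developed by Erschler and Kaimanovich \cite{EK23}. The closest earlier result in finite entropy is due to Zhang \cite{Zha26}, who enlarges the Poisson boundary by stopping a recurrent walk on a locally finite group. That method does not apply to finitely generated groups of superpolynomial growth, where generating walks are transient. See also \cite{FF26} for a different instability in finite entropy.

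The idea behind Theorem \ref{thm:main} is as follows. Take a point $x\in X$ with amenable stabilizer $H$. We add to a given measure a rare jump with two factors: an almost invariant random element of $H$, followed by a random element which sends any given point of $X$ close to $x$ with high probability. Let $a$ be the position of the walk before its first jump. The first factor erases almost all information about $a$ except the coset $aH$. The second puts the limit point near $ax$, and $ax$ determines $aH$. So $X$ records almost everything about $a$ that survives the jump. This can be expressed as an open condition on the measure, and Baire's theorem finishes the proof.

Section \ref{sec:criteria} gives two criteria which together identify the Poisson boundary, and Section \ref{sec:jumps} constructs the jumps. Theorems \ref{thm:countable}, \ref{thm:main} and \ref{thm:converse} are proved in Section \ref{sec:main}. Section \ref{sec:lamplighter} shows how to choose jumps which defeat a given bordification, and proves Theorem \ref{thm:lamplighter}. Section \ref{sec:entropy} proves Theorem \ref{thm:entropy}.

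\section{Criteria for a uniquely stationary model}\label{sec:criteria}

In Sections \ref{sec:criteria}--\ref{sec:main}, $G$ is a second countable locally compact group unless stated otherwise, and actions are jointly continuous. We regard $L^1(G)$ as the space of absolutely continuous real signed measures, and $\norm{\cdot}$ denotes the total variation norm of a measure. We write $\check\mu$ for the image of $\mu$ under inversion, $\mu^n$ for its convolution powers, and
\[
\mu_{[n]}=\frac1n\sum_{j=1}^n\mu^j .
\]

Let $Y$ be a compact $G$-space with a compatible metric $d\leq1$. For a probability measure $\eta$ on $G$, put
\[
c(\eta)=\sup_{y,y'\in Y}\int d(gy,gy')\,d\eta(g).
\]

\begin{lemma}\label{lem:unique}
Suppose that $\inf_nc(\mu^n)=0$. Then there is a random point $\xi\in Y$ such that $w_ny\to\xi$ in probability for every $y\in Y$. Its law $\nu$ is the only stationary measure on $Y$, and $w_n\nu\to\delta_\xi$ almost surely.
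\end{lemma}

\begin{proof}
For $m\geq n$, conditioning on $w_n^{-1}w_m$ gives $c(\mu^m)\leq c(\mu^n)$ and
\[
\EE\, d(w_ny,w_my')\leq c(\mu^n)\qquad(y,y'\in Y).
\]
So $w_ny$ is Cauchy in probability, its limit $\xi$ does not depend on $y$, and $\EE\,d(w_ny,\xi)\leq c(\mu^n)\to0$. A stationary measure exists by compactness. If $\nu$ is any such measure, then $w_n\nu\to\delta_\xi$ in probability, and taking expectations shows that $\nu$ is the law of $\xi$. The convergence is almost sure because $\int F\,d(w_n\nu)$ is a bounded martingale for each $F\in C(Y)$.
\end{proof}

The second criterion takes the place of the entropy criterion of \cite{Kai00}.

\begin{lemma}\label{lem:maximal}
Let $\mu\in\cP(G)$ and let $\nu$ be a stationary measure on $Y$. Suppose that
\begin{equation}\label{eq:maximal}
\inf_n\norm{\psi*\mu_{[n]}}\leq\norm{\psi*\nu}
\end{equation}
for all $\psi$ in a dense subset of the unit ball of $L^1(G)$. Then every bounded harmonic function has the form $P_\nu F$.
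\end{lemma}

\begin{proof}
Both sides of \eqref{eq:maximal} are homogeneous and $1$-Lipschitz in $\psi$, so it holds for all $\psi\in L^1(G)$. If $h$ is bounded and harmonic, then $\int h\,d\psi=\int h\,d(\psi*\mu_{[n]})$ for every $n$. Hence
\[
\Big|\int h\,d\psi\Big|\leq\norm{h}_\infty\norm{\psi*\nu}.
\]
Fix a probability measure $m$ equivalent to Haar measure. The measures $\psi*\nu$ form a linear subspace of $L^1(Y,m*\nu)$, on which $\psi*\nu\mapsto\int h\,d\psi$ is a well-defined bounded functional. By the Hahn--Banach theorem it is given by a bounded Borel function $F$. Thus $\int h\,d\psi=\int P_\nu F\,d\psi$ for all $\psi$, so $h=P_\nu F$ almost everywhere. Both functions are harmonic and $\mu$ is absolutely continuous, so they agree everywhere.
\end{proof}

To obtain \eqref{eq:maximal} from open conditions we remove $\nu$ from it. For $\psi\in L^1(G)$ and $F\in C(Y)$ of norm at most $1$, and a probability measure $\eta$ on $G$, define
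\[
D_{\psi,F}(\eta)=\norm{\psi*\eta}-\min_{y\in Y}\int F\,d(\psi*\eta*\delta_y).
\]
For probability measures $\eta,\eta'$ we have
\begin{equation}\label{eq:D}
|D_{\psi,F}(\eta)-D_{\psi,F}(\eta')|\leq2\norm{\eta-\eta'},\qquad
D_{\psi,F}(\eta*\eta')\leq D_{\psi,F}(\eta).
\end{equation}
The second inequality holds because convolving on the right by $\eta'$ can neither increase the norm nor decrease the minimum. If $\nu$ is $\mu$-stationary, we can bound the minimum over $y$ by the $\nu$-average and use $\mu_{[n]}*\nu=\nu$. This gives
\begin{equation}\label{eq:Dnu}
\norm{\psi*\mu_{[n]}}\leq\norm{\psi*\nu}+D_{\psi,F}(\mu_{[n]}).
\end{equation}

\section{Jumps toward a boundary point}\label{sec:jumps}

\subsection{The contracting factor}

In a strongly proximal space, any two non-empty closed invariant sets meet. So there is a unique minimal one, and it is a topological boundary.

\begin{lemma}\label{lem:contract}
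Let $Y$ be a strongly proximal compact $G$-space, let $x$ lie in its minimal subset, let $U$ be an open neighborhood of $x$, and let $\eps>0$. There is a finitely supported probability measure $\gamma$ on $G$ such that $(\gamma*\delta_y)(U)>1-\eps$ for every $y\in Y$.
\end{lemma}

\begin{proof}
Choose $f\in C(Y)$ with $0\leq f\leq1_U$ and $f(x)=1$. It suffices to find a convex combination of the functions $y\mapsto f(gy)$ which exceeds $1-\eps$ everywhere. Suppose there is none, and separate their convex hull from the open convex set $\{f'\in C(Y):f'>1-\eps\}$. The separating functional is bounded below on this set, so it is a positive multiple of a probability measure $\theta$. We get $\int f\,d(g\theta)\leq1-\eps$ for all $g$.

On the other hand, the orbit closure of $\theta$ contains a point mass $\delta_y$. The orbit closure of $y$ contains $x$, so the orbit closure of $\theta$ contains $\delta_x$. This contradicts $f(x)=1$.
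\end{proof}

\subsection{The erasing factor}

Let $X$ be a metrizable topological boundary.

\begin{definition}
A point $x\in X$ is a \emph{Reiter point} if for every $\psi\in L^1(G)$, every open neighborhood $U$ of $x$ and every $\eps>0$, there is a finitely supported probability measure $\lambda$ on $G$ with
\[
\norm{\psi*\lambda}<\norm{\psi*\delta_x}+\eps\qquad\text{and}\qquad(\lambda*\delta_x)(U)>1-\eps.
\]
\end{definition}

Note that $\psi*\lambda$ is a measure on $G$, while $\psi*\delta_x$ is a measure on $X$.

Let $\cL$ be the space of bounded functions $f$ on $G$ for which $a\mapsto f(a\,\cdot)$ is continuous in the supremum norm. The means on $\cL$ form a compact convex $G$-space under left translation, and the finitely supported probability measures are dense in it. If $F\in C(X)$, then $g\mapsto F(gx)$ belongs to $\cL$. Applying a mean $M$ to these functions defines a probability measure $M*\delta_x$ on $X$.

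\begin{lemma}\label{lem:mean}
Let $H$ be the stabilizer of $x$. If there is an $H$-invariant mean $M$ on $\cL$ with $M*\delta_x=\delta_x$, then $x$ is a Reiter point.
\end{lemma}

\begin{proof}
For $u\in L^\infty(G)$ and $\phi\in L^1(G)$, define the continuous function $u_\phi(g)=\int u\,d(\phi*\delta_g)$. We have
\begin{equation}\label{eq:uphi}
\norm{u_\phi}_\infty\leq\norm u_\infty\norm\phi,\qquad u_\phi(ag)=u_{\phi*\delta_a}(g).
\end{equation}
Since $a\mapsto\phi*\delta_a$ is norm continuous, $u_\phi\in\cL$. Let $J$ be the linear span of the measures $\phi*\delta_h-\phi$ with $\phi\in L^1(G)$ and $h\in H$.

We first show that $\dist(\psi,J)\leq\norm{\psi*\delta_x}$. By the Hahn--Banach theorem there is $u\in L^\infty(G)$ of norm at most $1$ which annihilates $J$ and satisfies $\int u\,d\psi=\dist(\psi,J)$. For $\rho\in\cP(G)$ and $h\in H$ we then have $u_\rho(gh)=u_\rho(g)$ for all $g$. Define $F$ on $X$ by $F(gx)=u_\rho(g)$, and by $F=0$ off the orbit of $x$. This function is Borel, because the orbit map sends closed sets to $\sigma$-compact sets. As $|F|\leq1$,
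\[
\int u\,d(\rho*\psi)=\int u_\rho\,d\psi=\int F\,d(\psi*\delta_x)\leq\norm{\psi*\delta_x}.
\]
Letting $\rho$ run through an approximate identity proves the claim.

Now pick $\psi_0\in J$ with $\norm{\psi-\psi_0}<\norm{\psi*\delta_x}+\eps/2$, and a net of finitely supported probability measures $\lambda_i\to M$. Since $\lambda_i*\delta_x\to\delta_x$, we may assume that $(\lambda_i*\delta_x)(U)>1-\eps$ for all $i$. For every $u\in L^\infty(G)$, the $H$-invariance of $M$ and \eqref{eq:uphi} give
\[
\int u\,d(\psi_0*\lambda_i)=\int u_{\psi_0}\,d\lambda_i\longrightarrow M(u_{\psi_0})=0.
\]
So $\psi_0*\lambda_i\to0$ weakly in $L^1(G)$. As in Day's convexity argument, Mazur's theorem gives a convex combination $\lambda$ of the $\lambda_i$ with $\norm{\psi_0*\lambda}<\eps/2$. Then $\norm{\psi*\lambda}<\norm{\psi-\psi_0}+\eps/2$, and $\lambda$ has both required properties.
\end{proof}

\begin{proposition}\label{prop:reiter}
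Every point with amenable stabilizer is a Reiter point. Moreover, $G$ has a metrizable topological boundary containing a Reiter point.
\end{proposition}

\begin{proof}
If the stabilizer $H$ of $x$ is amenable, restrict functions to $H$ and apply a left invariant mean. This gives a mean as in Lemma \ref{lem:mean}.

For the second assertion, fix $z\in\partial_FG$ with stabilizer $H$. The open sets $\{g:f(gz)\neq f(z)\}$, for $f\in C(\partial_FG)$, cover $G\setminus H$. By second countability, countably many of them do. The corresponding functions and their translates generate a separable unital $C^*$-algebra. Its spectrum is a metrizable quotient $\pi\colon\partial_FG\to X$. Then $X$ is a topological boundary, and the stabilizer of $x=\pi(z)$ is $H$.

Every compact convex $G$-space contains a topological boundary \cite[Chapter III]{Gla76}. So there is a continuous equivariant map $z'\mapsto M_{z'}$ from $\partial_FG$ to the means on $\cL$, and $M_z$ is $H$-invariant. The map $\pi'(z')=M_{z'}*\delta_x$ is continuous and equivariant, so its image is a minimal subset of $\Prob(X)$. By strong proximality this image contains a point mass, hence consists of point masses. We may therefore view $\pi'$ as a map to $X$.

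The image of $(\pi,\pi')$ is a minimal subset of $X\times X$. It meets the diagonal because $X$ is proximal, so $\pi'=\pi$. In particular $M_z*\delta_x=\delta_x$, and Lemma \ref{lem:mean} applies.
\end{proof}

\subsection{Combining the two factors}

\begin{proposition}\label{prop:jump}
Suppose that $X$ contains a Reiter point. Let $\psi\in L^1(G)$ have norm at most $1$, let $\beta$ be a probability measure on $G$, and let $\eps>0$. There are $F\in C(X)$ of norm at most $1$ and a probability measure $\kappa$ on $G$ such that $D_{\psi,F}(\beta*\kappa)\leq6\eps$.
\end{proposition}

\begin{proof}
Let $x$ be a Reiter point, and put $\phi=\psi*\beta$ and $r=\norm{\phi*\delta_x}\leq1$. Choose $F\in C(X)$ of norm at most $1$ with $\int F\,d(\phi*\delta_x)>r-\eps$. The function $f(y)=\int F\,d(\phi*\delta_y)$ is continuous and $|f|\leq1$, so $U=\{f>r-\eps\}$ is an open neighborhood of $x$.

Choose a finitely supported $\lambda$ with $\norm{\phi*\lambda}<r+\eps$ and $(\lambda*\delta_x)(U)>1-\eps$. The set $V=\{y:(\lambda*\delta_y)(U)>1-\eps\}$ is again an open neighborhood of $x$. Lemma \ref{lem:contract} gives $\gamma$ with $(\gamma*\delta_y)(V)>1-\eps$ for all $y$.

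Put $\kappa=\lambda*\gamma$. For every $y$ we have $(\kappa*\delta_y)(U)>1-2\eps$, and hence
\[
\int F\,d(\phi*\kappa*\delta_y)=\int f\,d(\kappa*\delta_y)\geq r-5\eps.
\]
On the other hand, $\norm{\phi*\kappa}\leq\norm{\phi*\lambda}<r+\eps$.
\end{proof}

\section{Proof of Theorems \ref{thm:countable}, \ref{thm:main} and \ref{thm:converse}}\label{sec:main}

\subsection{Inserting a rare jump}

Let $\cP$ be either $\cP(G)$ or $\cP_s(G)$, and fix $m\in\cP(G)$. Given $\mu_0\in\cP$ and $t\in(0,1)$, put
\begin{equation}\label{eq:beta}
\beta=t\sum_{k\geq0}(1-t)^k\mu_0^k .
\end{equation}
Given also a probability measure $\kappa$ on $G$, put
\begin{equation}\label{eq:mu}
\alpha=\kappa*m*\check m*\check\kappa,\qquad\mu=(1-t)\mu_0+t\alpha.
\end{equation}
Then $\alpha\in\cP_s(G)$, so $\mu\in\cP$, and $\norm{\mu-\mu_0}\leq2t$. Sample each increment of the $\mu$-random walk by first choosing one of the two summands, and let $\tau$ be the first time that $\alpha$ is chosen. Then $w_{\tau-1}$ has law $\beta$. Since $\beta$ does not depend on $\kappa$, we may choose $\kappa$ in terms of $\beta$.

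\begin{proposition}\label{prop:unique}
If $Y$ is a strongly proximal compact metrizable $G$-space, then $\inf_nc(\mu^n)=0$ for generic $\mu\in\cP$.
\end{proposition}

\begin{proof}
For $\eps>0$, the set of $\mu$ with $\inf_nc(\mu^n)<5\eps$ is open. We show that it is dense. Fix $\mu_0$ and $t$, and a compact set $K$ with $\beta(K)>1-\eps$. Choose an open neighborhood $U$ of a point of the minimal subset such that $aU$ has diameter less than $\eps$ for all $a\in K$. Let $\kappa$ be the measure given by Lemma \ref{lem:contract}, and define $\mu$ by \eqref{eq:mu}. Then $(\alpha*\delta_y)(U)>1-\eps$ for every $y$.

On the event $\{\tau\leq n\}$ write $w_n=agb$, where $a=w_{\tau-1}$ and $g=g_\tau$. Given $\tau$, $a$ and $b$, the element $g$ has law $\alpha$. Fix $y,y'\in Y$. Outside an event of probability at most $(1-t)^n+3\eps$ we have $\tau\leq n$, $a\in K$ and $gby,gby'\in U$. Thus $c(\mu^n)\leq(1-t)^n+4\eps$.
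\end{proof}

\begin{proposition}\label{prop:poisson}
If a metrizable topological boundary $X$ contains a Reiter point, then it satisfies condition (iii) of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
For $\psi$ in the unit ball of $L^1(G)$ and $\eps>0$, let $\mathcal U(\psi,\eps)$ be the set of $\mu\in\cP$ such that $D_{\psi,F}(\mu_{[n]})<7\eps$ for some $n$ and some $F$ in the unit ball of $C(X)$. This set is open by \eqref{eq:D}.

To see that it is dense, fix $\mu_0$ and $t$. Take $F$ and $\kappa$ from Proposition \ref{prop:jump} for the measure \eqref{eq:beta}, and define $\mu$ by \eqref{eq:mu}. Since $\beta*(\delta_e-(1-t)\mu_0)=t\delta_e$, we have
\[
\delta_e-\beta*\alpha=t^{-1}\beta*(\delta_e-\mu).
\]
Convolving on the right with $\mu_{[n]}$ gives
\[
\norm{\mu_{[n]}-\beta*\alpha*\mu_{[n]}}=\frac1{tn}\norm{\beta*(\mu-\mu^{n+1})}\leq\frac2{tn}.
\]
The measure $\beta*\alpha*\mu_{[n]}$ is obtained from $\beta*\kappa$ by convolving on the right. So by \eqref{eq:D},
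\[
D_{\psi,F}(\mu_{[n]})\leq D_{\psi,F}(\beta*\kappa)+\frac4{tn}\leq6\eps+\frac4{tn},
\]
and $\mu\in\mathcal U(\psi,\eps)$.

Let $\psi$ range over a countable dense subset of the unit ball, and $\eps$ over the positive rationals. A generic $\mu$ lies in all the sets $\mathcal U(\psi,\eps)$ and satisfies Proposition \ref{prop:unique}. By Lemma \ref{lem:unique}, it has a unique stationary measure $\nu$ on $X$, and $w_n\nu$ converges almost surely to a point mass. By \eqref{eq:Dnu} it satisfies the hypothesis of Lemma \ref{lem:maximal}. Hence $(X,\nu)$ is the Poisson boundary.
\end{proof}

\subsection{Conclusion of the proofs}

A generic $\mu\in\cP$ has full support, since giving positive mass to a fixed non-empty open set is an open and dense condition. In particular, it is admissible.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:reiter} and \ref{prop:poisson} show that (i) implies (iii), and that some metrizable topological boundary satisfies (iii). By Baire's theorem, (iii) implies (ii). Finally, the action on the Poisson boundary of an admissible measure is amenable in the sense of Zimmer \cite{Zim78}, and almost every stabilizer of an amenable action is amenable \cite{AEG}. So (ii) implies (i).
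\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:countable}]
Take $X$ from Theorem \ref{thm:main} and fix $x\in X$. Let $G\cup\{\infty\}$ be the one-point compactification, and topologize $G\sqcup X$ as the closed invariant subset
\[
\{(g,gx):g\in G\}\cup(\{\infty\}\times X)\subset(G\cup\{\infty\})\times X.
\]
The accumulation points of $G$ form a non-empty closed invariant subset of $X$, so $G$ is dense by minimality. For generic $\mu$, the points $w_nx$ converge in probability to a point of law $\nu$, by Proposition \ref{prop:unique} and Lemma \ref{lem:unique}. Also $w_n\to\infty$ in probability, as for any fully supported walk on an infinite group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Let $d\leq1$ be a metric on the compactification $\widehat G$, and fix $\eps>0$. The sets
\[
C_N=\Big\{\mu\in\cP(G):\EE\sup_{n\geq N}d(w_N,w_n)\leq\eps\Big\}
\]
are closed, because the expectation is an increasing limit of continuous functions of $\mu$. Their union contains every measure whose walk converges almost surely. Hence some $C_N$ has an interior point $\mu_0$. Choose $t<\eps/N$ so small that $(1-t)\mu_0+t\delta_y\in C_N$ for every $y\in G$.

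For the walk driven by this measure, let $\tau$ be the first time that the summand $\delta_y$ is chosen. Then $w_{\tau-1}$ has the law $\beta$ in \eqref{eq:beta}, $w_\tau=w_{\tau-1}y$, and $\PP(\tau\leq N)\leq\eps$. By the triangle inequality,
\[
\int d(a,ay)\,d\beta(a)\leq3\eps .
\]
This holds for every $y\in G$, and by continuity for every $y\in\widehat G$. So for any probability measure $\theta$ on $\widehat G$ there is $a\in G$ with $\int d(a,ay)\,d\theta(y)\leq3\eps$. As $\eps$ is arbitrary, $\widehat G$ is strongly proximal.

Let $X$ be its minimal subset. By Proposition \ref{prop:unique} and Lemma \ref{lem:unique}, the given non-meagre set contains a fully supported $\mu$ with a unique stationary measure on $\widehat G$. This measure is carried by $X$, since $X$ carries some stationary measure. It is also the law of $\lim w_n$. Thus $X$ satisfies condition (ii).
\end{proof}

\section{Proof of Theorem \ref{thm:lamplighter}}\label{sec:lamplighter}

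\subsection{Jumps which defeat a bordification}

This subsection applies to any countable group $G$ with a bordification $\widehat G$. Since $\widehat G$ is separable and metrizable, there is a continuous injection $\Phi$ from $\widehat G$ into the ball of radius $1/2$ of a real Hilbert space. For $s\in G$ and $y\in\widehat G$, put
\[
\Delta_s(y)=\Phi(sy)-\Phi(y).
\]
This vector has norm at most $1$, and it vanishes exactly when $sy=y$. The first lemma picks a single jump after which $\Delta_s$ has almost no positive correlation with its previous value. Using one element, and not a whole F\o lner set, is what keeps the entropy finite.

\begin{lemma}\label{lem:choice}
Let $a$ and $s$ be random elements of $G$, let $\eta$ be a finitely supported probability measure on $G$, and let $\rho\in G$. There is $\sigma\in(\supp\eta)\rho$ such that
\[
\EE\langle\Delta_s(a),\Delta_s(a\sigma)\rangle\leq\EE\norm{(a^{-1}sa)\eta-\eta}.
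\]
\end{lemma}

\begin{proof}
Put $h=a^{-1}sa$, so that $sag\rho=ahg\rho$. Then
\[
\int\Delta_s(ag\rho)\,d\eta(g)=\int\Phi(ag\rho)\,d(h\eta-\eta)(g),
\]
which has norm at most $\norm{h\eta-\eta}$. So the inequality holds on average over $\sigma=g\rho$, with $g$ of law $\eta$.
\end{proof}

The second lemma shows that such jumps force the limit point to have a stabilizer.

\begin{lemma}\label{lem:fixed}
Suppose that $w_n\to\xi$ almost surely in $\widehat G$. Let $\tau_k\to\infty$ be random times, let $s_k$ be random elements of a finite set $S\subset G$, and let $E_k$ be events. If
\[
\limsup_k\EE\big[1_{E_k}\langle\Delta_{s_k}(w_{\tau_k-1}),\Delta_{s_k}(w_{\tau_k})\rangle\big]\leq0,
\]
then $\xi$ is fixed by an element of $S$ with probability at least $\liminf_k\PP(E_k)$.
\end{lemma}

\begin{proof}
Let $V=\min_{s\in S}\norm{\Delta_s(\xi)}^2$. The difference between the inner product and $\norm{\Delta_{s_k}(\xi)}^2$ is bounded and tends to $0$ almost surely. Hence $\EE[1_{E_k}V]\to0$. For $r>0$ we have $\PP(E_k)\leq\PP(V\leq r)+r^{-1}\EE[1_{E_k}V]$. Let $k\to\infty$ and then $r\to0$.
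\end{proof}

\subsection{The lamplighter group}

Write the elements of $G=(\ZZ/2\ZZ)\wr\ZZ$ as pairs $(c,n)\in\mathbb F_2[z^{\pm1}]\times\ZZ$, with product $(c,n)(c',n')=(c+z^nc',n+n')$. We call $n$ the \emph{position}. The measure will be
\[
\mu=\sum_{k\geq1}(q_k-q_{k+1})\delta_{\sigma_k},\qquad\sigma_k=(c_k+1,k),
\]
where $c_k$ involves only negative powers of $z$, $q_1=1$, and $0<q_k\leq q_{k-1}/k$ for $k\geq2$. Any such measure has finite entropy, and its drift on $\ZZ$ is $\sum_kq_k\in[1,2]$. We take $c_1=c_2=0$ and $q_2=1/2$. Then $\sigma_1$ and $\sigma_2$ generate $G$. Put $s=(z,0)$, so that $s\sigma_2=\sigma_1^2$.

Let $\tau_k$ be the first time that an increment has index at least $k$, and let $a_k=w_{\tau_k-1}$. The law of $a_k$ depends only on $q_1,\dots,q_k$ and $\sigma_1,\dots,\sigma_{k-1}$. Its expected position is at most $2/q_k$.

Let $k\geq3$, and suppose the earlier choices have been made. Since $\varphi(r)/r\to0$, we can choose $q_k\leq q_{k-1}/k$ so small that $R_k=\lceil k/q_k\rceil$ satisfies $q_k\varphi(5R_k)\leq2^{-k}$. Let $\eta$ be the uniform measure on the finite group of lamp configurations supported in $[-R_k,-1]$.

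If $a_k$ has position $n$, then $a_k^{-1}sa_k=(z^{1-n},0)$. This element preserves $\eta$ when $2\leq n\leq R_k$. We have $\PP(n>R_k)\leq2/k$ by Markov's inequality, and $\PP(n\leq1)\leq\PP(\tau_k\leq2)\leq2q_k$. Lemma \ref{lem:choice} with $\rho=(1,k)$ therefore gives an element $\sigma_k$ of the required form with
\begin{equation}\label{eq:lamp}
\EE\langle\Delta_s(a_k),\Delta_s(a_k\sigma_k)\rangle\leq4/k+4q_k.
\end{equation}
Its length is at most $3R_k+k+1\leq5R_k$, so $\sum_g\mu(g)\varphi(|g|)<\infty$.

Suppose now that $\widehat G$ realizes the Poisson boundary of $\mu$, with limit point $\xi$ of law $\nu$. The event $E_k=\{g_{\tau_k}=\sigma_k\}$ is independent of $a_k$, and its probability $1-q_{k+1}/q_k$ tends to $1$. By \eqref{eq:lamp} and Lemma \ref{lem:fixed}, $s\xi=\xi$ almost surely.

On the other hand, the $\sigma_k$ freely generate a free semigroup. Indeed, if $\sigma_{k_1}\cdots\sigma_{k_l}=(c,n)$, then the top degree of $c$ is $n-k_l$. This determines the last factor, and inductively all of them. So $g_1$ is the first letter of $w_n$ for every $n\geq1$, and is a shift-invariant function of the path. Hence $g_1=Z(\xi)$ almost surely for some Borel function $Z$. Conditioning on the first increments gives
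\[
Z(\sigma_2y)=\sigma_2,\qquad Z(s\sigma_2y)=Z(\sigma_1^2y)=\sigma_1
\]
for $\nu$-almost every $y$. Thus $s\xi\neq\xi$ almost surely on the event $\{g_1=\sigma_2\}$, a contradiction.\qed

\section{Proof of Theorem \ref{thm:entropy}}\label{sec:entropy}

Let $Q$ be the given ICC quotient of $G$. A bar will denote images in $Q$. Fix a bordification $\widehat G$, and keep the notation $\Delta_s$ from Section \ref{sec:lamplighter}. We use two known results.

The first is Kennedy's theorem \cite{Ken20}: a group which is not $C^*$-simple has an amenable subgroup all of whose conjugates meet a fixed finite set of non-trivial elements. Apply it to $Q$, take the preimage of the subgroup, and lift the finite set. We obtain an amenable subgroup $H\leq G$, a finite set $S\subset G$ with $e\notin\bar S$, and a map $a\mapsto s(a)$ from $G$ to $S$ such that
\begin{equation}\label{eq:confined}
a^{-1}s(a)a\in H\qquad\text{for every }a\in G.
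\end{equation}

The second is the existence of superswitching elements in ICC groups. For every finite $T\subset Q$ there are infinitely many $\theta\in Q$ such that
\begin{equation}\label{eq:switch}
x\theta^{\pm1}y=x'\theta^{\pm1}y'\text{ with }x,y,x',y'\in T\quad\Longrightarrow\quad x=x',
\end{equation}
for all choices of the two signs. This is proved in \cite{FHTV} for amenable groups and in \cite{EK23} in general; see also \cite[Lemma 3.2]{CF25}.

\subsection{Switching elements}

We need to be able to multiply such an element on the left by any member of a F\o lner set.

\begin{lemma}\label{lem:switch}
Let $F,L\subset G$ be finite, with $F$ symmetric and $e\in F$. There is $\rho\in G$ such that every $\sigma\in L\rho$ satisfies:
\begin{enumerate}
\item[(a)] $\bar\sigma\notin\bar F^5$;
\item[(b)] if $x\bar\sigma^{\pm1}y=x'\bar\sigma^{\pm1}y'$ with $x,y,x',y'\in\bar F$ and any two signs, then $x=x'$.
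\end{enumerate}
\end{lemma}

\begin{proof}
Choose $c\in Q\setminus\bar L^{-1}\bar F^2$, and put $W=\bar F\cup\bar Lc\cup(\bar Lc)^{-1}$. Choose $\theta\notin W^6$ satisfying \eqref{eq:switch} for $T=W^2$, and let $\rho$ be a lift of $c\theta$. Then $\bar\sigma=v\theta$ for some $v\in\bar Lc$, and $v\notin\bar F^2$.

Property (a) follows from $\theta\notin W^6$. For (b), write $x\bar\sigma y=(xv)\theta y$ and $x\bar\sigma^{-1}y=x\theta^{-1}(v^{-1}y)$, and apply \eqref{eq:switch}. If the signs agree, we get $x=x'$. If they differ, we get $xv=x'$ or $x=x'v$, which contradicts $v\notin\bar F^2$.
\end{proof}

\subsection{Construction of $\mu$}

Enumerate $G=\{u_1,u_2,\dots\}$. Given a sequence $(\sigma_j)_{j\geq1}$, sample an increment in three steps.
\begin{enumerate}
\item Choose a \emph{level} $j\geq1$ with probability $1/(j(j+1))$.
\item Take $u_j$ with probability $2^{-j}$, and otherwise take the \emph{spike} $\sigma_j$.
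\item Invert the result with probability $1/2$.
\end{enumerate}
Let $\mu$ be the law of the increment. It is symmetric and fully supported. Its entropy is at most $\log4$ plus the entropy of the level, which is finite.

The level is at least $j$ with probability $1/j$. Let $T_j$ be the first time that this happens, and put $a_j=w_{T_j-1}$. The law of $a_j$ depends only on $\sigma_1,\dots,\sigma_{j-1}$, and $a_j$ is independent of the three choices made at time $T_j$. Put
\[
A_j=\{e\}\cup\{u_i^{\pm1},\sigma_i^{\pm1}:i<j\},\qquad F_j=A_j^{\,j^2}.
\]

We choose the spikes in blocks $2^k\leq j<2^{k+1}$, for $k\geq0$. Suppose the earlier blocks have been chosen. Put $b_k=a_{2^k}$ and $s_k=s(b_k)$. By \eqref{eq:confined} and the amenability of $H$, there is a finitely supported probability measure $\eta_k$ on $H$ with
\[
\EE\norm{(b_k^{-1}s_kb_k)\eta_k-\eta_k}\leq2^{-k}.
\]
For each $j$ in the block in turn, take $\rho$ from Lemma \ref{lem:switch} with $F=F_j$ and $L=\supp\eta_k$. Then take $\sigma_j\in L\rho$ from Lemma \ref{lem:choice}. Thus $\sigma_j$ satisfies (a) and (b) for $F_j$, and
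\begin{equation}\label{eq:block}
\EE\langle\Delta_{s_k}(b_k),\Delta_{s_k}(b_k\sigma_j)\rangle\leq2^{-k}\qquad(2^k\leq j<2^{k+1}).
\end{equation}

\subsection{Recovering the prefixes}

We show that $\bar a_j$ can be read from any later position of the walk. The argument follows \cite{FHTV,EK23}.

Let $B_j=\bar F_j\bar\sigma_j^{\pm1}\bar F_j$. By (a), this set is disjoint from $\bar F_j^3$, which contains $\bar F_j$ and all $B_i$ with $i<j$. So the sets $B_j$ are pairwise disjoint. By (b), we can define a map $\pre\colon Q\to Q$ by
\[
\pre(x\bar\sigma_j^{\pm1}y)=x\qquad(x,y\in\bar F_j),
\]
with $\pre=e$ outside $\bigcup_jB_j$. If $q\in B_j$, then $\pre(q)$ lies in no $B_i$ with $i\geq j$. So the sequence $q,\pre(q),\pre^2(q),\dots$ always reaches $e$. Let $\pi_j(q)$ be its first term in $\bar F_j$.

\begin{lemma}\label{lem:prefix}
Let $g\in G$. Almost surely, for all large $j$ and all $n\geq T_j-1$, we have $\pi_j(\bar g\bar w_n)=\bar g\bar a_j$.
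\end{lemma}

\begin{proof}
Call $i$ a \emph{record} if the increment at time $T_i$ has level exactly $i$. Consider the following conditions on $i$.
\begin{enumerate}
\item $T_{i+1}\leq i^2$.
\item If $i$ is a record, then the increment at time $T_i$ is $\sigma_i^{\pm1}$, and no other increment before time $T_{i+1}$ has level $i$.
\end{enumerate}
The first fails with probability $(1-1/(i+1))^{i^2}$, and the second with probability at most $2^{-i}+(i+1)^{-2}$. By the Borel--Cantelli lemma, we may take $j$ so large that both hold for all $i\geq j$, and that $g\in A_j$.

We use induction on $n$. For $n=T_j-1$ we have $gw_n=ga_j\in F_j$, and the claim is clear. Let $n\geq T_j$, and let $i\geq j$ be the largest level among the first $n$ increments. Then $i$ is a record and $T_i\leq n<T_{i+1}\leq i^2$. Hence
\[
gw_n=(ga_i)\sigma_i^{\pm1}b\qquad\text{with }ga_i,b\in F_i.
\]
So $\bar g\bar w_n$ lies in $B_i$, and therefore outside $\bar F_j$. Its image under $\pre$ is $\bar g\bar w_{T_i-1}$. Since $T_j-1\leq T_i-1<n$, the induction hypothesis applies.
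\end{proof}

\subsection{Conclusion}

Suppose that $\widehat G$ realizes the Poisson boundary of $\mu$, with limit point $\xi$.

Let $\tau_k=T_{2^k}$, and let $E_k$ be the event that the increment at time $\tau_k$ has level less than $2^{k+1}$, is a spike, and is not inverted. Then $\PP(E_k)\geq1/8$. The choices made at time $\tau_k$ are independent of $b_k=w_{\tau_k-1}$, so \eqref{eq:block} gives the hypothesis of Lemma \ref{lem:fixed}. Hence, with probability at least $1/8$, the point $\xi$ is fixed by an element of $S$.

For a path $\omega=(\omega_n)$ in $G$, let $\zeta_j(\omega)$ be the eventual value of $\pi_j(\bar\omega_n)$, or $e$ if there is none. This is a shift-invariant function, so there is a Borel function $Z_j$ with $\zeta_j((w_n))=Z_j(\xi)$ almost surely. Let $s\in S$. Conditioning on the event $\{g_1=s\}$, which has positive probability, and shifting the path shows that $\zeta_j((sw_n))=Z_j(s\xi)$ almost surely. By Lemma \ref{lem:prefix}, almost surely for all large $j$,
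\[
Z_j(s\xi)=\bar s\bar a_j\neq\bar a_j=Z_j(\xi).
\]
So almost surely no element of $S$ fixes $\xi$, a contradiction.\qed

\end{document}
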